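# Two barriers for k-Set Cover: beating 4/3 for k = 3 and ln k − O(1) for large k

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

In *k-Set Cover* we are given a family of sets of size at most k, with positive costs. We seek a cheapest subfamily covering the ground set V. Write H_k = 1 + 1/2 + … + 1/k.

### Best previous results

**Unit costs, k = 3.** Duh and Fürer [DF] obtained ratio 4/3 in 1997. To my knowledge this has not been improved.

**General costs.** The greedy algorithm has ratio H_k, even against the LP optimum [J, L, C]. Hassin and Levin [HL] obtained H_k − Ω(k⁻⁸). The best bound is H_k − Ω((log k)²/k), due to Gupta, Lee and Li [GLL].

**Unit costs, large k.** The best bound I know is H_k − 0.6402 + O(1/k), due to Fürer and Yu [FY], who remark that it "might be the best possible result".

**Lower bounds.** Trevisan [T] proved hardness ln k − O(ln ln k), and [GLL] asks where the truth lies. For large k, the unit-cost integrality gap is known to lie between ln k − 12 ln ln k and H_k − 1/6; see [BH].

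### New results

**Theorem 1.** Unit-cost 3-Set Cover has a randomized polynomial-time algorithm with expected ratio at most 4/3 − 10⁻¹⁷.

**Theorem 2.** Let k be sufficiently large. Let x be a fractional cover of cost C = Σ w_S x_S with Σ w_S x_S |S| ≤ kC. (This holds if all sets have size at most k.) A randomized algorithm finds a cover of expected cost at most

$$\left(\ln k-\tfrac19\ln\ln\ln k+27\right)C.$$

Its running time is polynomial, with exponent independent of k.

Thus 4/3 is not the approximation threshold for k = 3. For large k, neither the threshold nor the integrality gap is ln k − O(1), with or without costs.

Theorem 2 also improves the classical Arnautov–Payan bound n(1 + ln(d+1))/(d+1) on the domination number.

**Corollary 3.** Let k = d+1 be large. Every n-vertex graph of minimum degree d has a dominating set of size at most (ln k − (1/9) ln ln ln k + 27)·n/k.

*Proof.* Trim the closed neighbourhoods so that each vertex lies in exactly k of them, and take x ≡ 1/k. ∎

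The improvements are qualitative. I have not optimized the constants, and the gap between ln ln ln k and Trevisan's ln ln k remains open.

### Overview of the method

The question for k = 3 is suggested by Neuwohner's paper on 2-3-Set Packing [N], whose hereditary case is the complement of unit-cost 3-Set Cover. That paper represents improvements as *binoculars*, which are subgraphs of an auxiliary graph with more edges than nodes [BF]. It sharpens the resulting count by first factoring out *neutral* exchanges. In hereditary instances it builds improvements by *trimming* optimal sets.

Section 2 has a similar outline. The binocular count alone gives the Duh–Fürer bound. The new neutral operation is the contraction of a pair of elements. In the count, a contraction is free if the optimum separates the pair, and it gains a unit otherwise. Either an LP reveals pairs worth contracting, or it has a large solution with small codegrees, which random rounding handles.

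Section 3 develops the codegree dichotomy for large k. It replaces the binocular count by an argument inspired by hypergraph containers [BMS, ST].

The two sections use independent notation. As usual, I ignore the negligible error from sampling with finite precision.

## 2. Proof of Theorem 1

Close the family 𝓕 under subsets, and let n = |V|. We seek a partition of V into few members of 𝓕, called *singles*, *pairs* and *triples* according to size. Let opt(𝓕) be the minimum number of parts in a partition, and σ(𝓕) the minimum number of singles.

### 2.1 The binocular count

Lemma 4 and Corollary 5 are essentially due to [DF]. We need the precise form below.

**Lemma 4.** Let A and B be partitions, where A has a₁ singles and a₂ pairs.

(a) If A has more singles than B, then some partition has fewer singles than A and has the same triples, apart from at most one added or removed triple.

(b) If a₁ = σ(𝓕) and a₁ + a₂ > |B|, then some partition has σ(𝓕) singles, all the triples of A, and exactly two more triples.

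*Proof.* Form a multigraph whose nodes are the parts of B. Each pair of A is an edge, possibly a loop. Each single of A is a half-edge, contributing 1 to the degree of its node. All degrees are at most 3.

To *switch* a subgraph H, delete its edges and half-edges from A. Then insert its nodes, trimmed to the freed elements. A node of degree i in H becomes a part of size i.

(b) Count half-edges as edges, and take a minimal subgraph H with more edges than nodes. It has exactly one more edge than nodes, and minimum degree at least 2. If it has j half-edges, the degree sum shows that exactly 2−j nodes have degree 3. Switching H removes j singles, creates none, and adds 2−j triples. Since a₁ is minimum, j = 0.

(a) Consider a component containing a half-edge.

- If it has a second half-edge, switch both together with a path joining them.
- If it has a cycle, switch the cycle, the half-edge, and a shortest path between them.
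- Otherwise it is a tree with one half-edge, so it has a node of degree 1. Suppose this node is not a single of B. Then it contains an element z of a triple of A. Split that triple into {z} and a pair. This creates a second half-edge, and we switch as in the first case.

Each of these moves gives the required partition. If none applies, each single of A lies in its own component, which contains a single of B. This contradicts the hypothesis. ∎

**Corollary 5.** In polynomial time we can compute σ(𝓕) and a partition A with

$$3|A|\le n+\sigma(\mathcal F)+\mathrm{opt}(\mathcal F).$$

*Proof.* For a fixed set of disjoint triples, a maximum matching gives the completion with fewest singles. So the improvements in Lemma 4 can be found by enumeration. Apply those of type (a) while possible, and then those of type (b). At the end a₁ = σ(𝓕) and a₁ + a₂ ≤ opt(𝓕). Finally, 3|A| = n + 2a₁ + a₂. ∎

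Fix an optimal partition B with b parts, of which b_i have size i. Then b ≤ n ≤ 3b. Since σ(𝓕) ≤ b₁,

$$n+\sigma(\mathcal F)+b\le 4b-(b_1+b_2).\tag{1}$$

### 2.2 Neutral contractions

Let Q be a set of disjoint pairs of 𝓕. Define 𝓕/Q by making each pair of Q one element and keeping the members of 𝓕 that split no pair of Q. This is a subset-closed instance on n − |Q| elements, and its partitions are also partitions of V.

Call Q *safe* if σ(𝓕/Q) ≤ σ(𝓕). Corollary 5 lets us test this. (A similar restriction on singles appears in [DF, FY].) Call a pair *correct* if it lies in a part of B, and let g(Q) count the correct pairs of Q.

**Lemma 6.** Let Q be safe.

(a) Corollary 5 applied to 𝓕/Q gives a partition with at most (4b − g(Q))/3 parts.

(b) All but at most b₁ + 5|Q| triples F of B have the following property: F avoids the pairs of Q, and Q ∪ {p} is safe for every pair p ⊂ F.

*Proof.* (a) For each incorrect pair of Q, trim its elements out of B and make it a new part. This shows opt(𝓕/Q) ≤ b + |Q| − g(Q). Hence, using (1),

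$$3|A|\le (n-|Q|)+\sigma(\mathcal F)+(b+|Q|-g(Q))\le 4b-g(Q).$$

(b) Trim all pairs of Q out of B, and make each a single of 𝓕/Q. This destroys at most 2|Q| triples and leaves at most b₁ + 3|Q| singles. Apply Lemma 4(a) in 𝓕/Q until σ(𝓕/Q) singles remain. Each application destroys at most one further triple.

If p lies in a surviving triple of B, the resulting partition is also a partition for 𝓕/(Q ∪ {p}), with the same singles. So Q ∪ {p} is safe. ∎

### 2.3 Small codegrees

For nonnegative weights x on the triples, write |x| = Σ x_F, d_v = Σ_{F∋v} x_F, and y_{uv} = Σ_{F∋u,v} x_F for u ≠ v. We call y_{uv} a *codegree*, and call x a *fractional matching* if all d_v ≤ 1. Put δ = 10⁻¹¹.

The next lemma is a simple quantitative form of Rödl's nibble [R].

**Lemma 7.** Given a fractional matching x with |x| ≥ 0.32n and all codegrees at most δ, we can find disjoint triples whose expected number is at least 0.28n.

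*Proof.* Let q = 1/50. We first describe one round, for a fractional matching with codegrees at most β ≤ 1.

Give each singleton {v} the weight x_{\{v\}} = 1 − d_v. Every triple or singleton R independently receives Poisson(qx_R) marks. Select a triple if it has exactly one mark and meets no other marked set. The selected triples are disjoint, and their expected number is at least qe^{−3q}|x|.

Let W be the set of elements in no marked set, and put x̃_F = e^{2q}x_F·1[F ⊆ W]. We have

$$\Pr[v\in W]=e^{-q},\qquad e^{-3q}\le\Pr[F\subseteq W]\le e^{-3q+3q\beta}.$$

In particular, E|x̃| ≥ e^{−q}|x|.

Condition on v ∈ W. The new degree d̃_v has mean at most e^{3qβ}. Changing whether a set R ∌ v is marked changes d̃_v by at most c_R = e^{2q} Σ_{u∈R} y_{uv} ≤ 3βe^{2q}. Also Σ_R x_R c_R ≤ 2e^{2q}. By the Efron–Stein inequality,

$$\operatorname{Var}\tilde d_v\le\sum_R qx_Rc_R^2\le 6q\beta e^{4q}\le0.13\beta.$$

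Therefore E(d̃_v − 1)⁺ ≤ e^{3qβ} − 1 + ½√(0.13β) ≤ √β/4.

Decrease weights at overloaded elements. This gives a fractional matching x′ inside W, with codegrees at most e^{2q}β and

$$\mathbb E|x'|\ge e^{-q}|x|-n\sqrt\beta/4.$$

Run 150 rounds, numbered from 0. Throughout, β ≤ e⁶δ. The expected weight before round i is therefore at least

$$e^{-qi}|x|-\frac{ne^3\sqrt\delta}{4(1-e^{-q})}\ge e^{-qi}|x|-0.001n.$$

The expected total number of selected triples is at least e^{−0.06}(1 − e^{−3})·0.32n − 0.003n > 0.28n. ∎

### 2.4 The algorithm

Return the better of the partition from Corollary 5 and the partition constructed below. If b₁ + b₂ > n/1000, the former has ratio at most 4/3 − 1/3000 by (1). So assume b₁ + b₂ ≤ n/1000, which implies b₃ ≥ 0.332n.

By linear programming, find a fractional matching x that maximizes |x| subject to all codegrees being at most δ.

**Case 1: |x| ≥ 0.32n.** Take the triples from Lemma 7 and cover the remaining elements by singles. The expected number of parts is at most n − 0.56n ≤ 1.32b.

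**Case 2: |x| < 0.32n.** Call a pair *heavy* if its codegree exceeds δ/2. The codegrees sum to 3|x| ≤ n, so there are at most 2n/δ heavy pairs.

Let B′ consist of the triples of B that contain no heavy pair. The vector (1 − δ/2)x + (δ/2)1_{B′} is feasible for the LP, so |B′| ≤ |x|. Thus at least 0.012n triples of B contain a heavy pair.

Start with Q = ∅ and repeat the following step ⌈n/1000⌉ times. Choose uniformly among the heavy pairs p that avoid the pairs of Q and make Q ∪ {p} safe, and add p to Q. Stop early if there is no such pair.

Before each step |Q| < n/1000. By Lemma 6(b), at least 0.006n of the candidates are correct. Each step therefore chooses a correct pair with probability at least 0.003δ, and E g(Q) ≥ 3·10⁻⁶δn.

Lemma 6(a) now gives a partition of expected size at most (4/3 − 10⁻¹⁷)b. This proves Theorem 1. ∎

## 3. Proof of Theorem 2

### 3.1 Algorithm and notation

First trim the sets so that Σ_{S∋v} x_S = 1 for every v. To do this, remove an overcovered element from its sets one at a time, splitting at most one set into two copies of the same cost. This adds at most |V| sets and preserves C and the size hypothesis. From now on we use the trimmed family.

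Put

$$\mu=(\ln\ln k)^{1/9},\qquad T=\ln(k/\mu).$$

**Algorithm.** Give each set S an independent Poisson clock of rate x_S. Buy every set that rings by time T. Cover the remaining elements by the greedy algorithm, which repeatedly buys a set minimizing cost per newly covered element.

The first phase has expected cost at most TC. We show that the greedy phase has expected cost at most 27C.

Let U_t be the set of elements uncovered at time t, and let U = U_T. Define

$$y_{uv}=\sum_{S\ni u,v}x_S,\qquad \pi_v=\sum_{S\ni v}x_Sw_S,\qquad c_v=\min_{S\ni v}w_S.$$

Here y_{vv} = 1. For a vector f, write f(X) = Σ_{v∈X} f_v. Then π(V) ≤ kC.

Call S *affordable* for v if v ∈ S and w_S ≤ 2π_v. By Markov's inequality, the affordable sets for v have x-mass at least 1/2.

The analysis uses the parameters

$$h=1+\ln(2\mu),\quad D=h\mu,\quad L=\lceil3D^2\rceil,\quad K=(5D^L)^L,\quad \eta=\frac1{K\mu(1+\ln T)}.$$

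We have ηL² ≤ 1, ln(1 + 1/η) = O(μ⁴h⁵), and ln T ∼ μ⁹. Hence for large k we have μ ≥ 8 and

$$m:=\left\lfloor\frac{\ln T}{\ln(1+1/\eta)}\right\rfloor\ge4LD^2.\tag{2}$$

### 3.2 A time at which codegrees are small

Given s ∈ [1,T], put

$$a=e^s,\qquad \delta=\eta/s,\qquad A=U_{T-s}.$$

Call u and v *close* if y_{uv} > δ. Every element is close to itself. Call S *bad* if |S ∩ A| > Da, or if S ∩ A contains more than a²/(2L) ordered close pairs. Otherwise S is *good*.

**Lemma 8.** There is a deterministic choice of s with 1/δ ≤ T and

$$\sum_S w_Sx_S\Pr[S\text{ is bad}]\le 2C/h.$$

*Proof.* Fix S. The process ρ(t) = e^{t−T}|S ∩ U_t| is a nonnegative martingale with no upward jumps. Let ζ be the first time that ρ ≥ D. Then Pr[ζ ≤ T] ≤ ρ(0)/D.

For u,v ∈ S, let I_{uv}(t) = e^{2(t−T)}·1[u,v ∈ U_t]. The sets meeting {u,v} ring at total rate 2 − y_{uv}. Hence I_{uv}(t) − ∫₀ᵗ y_{uv}I_{uv}(r) dr is a martingale. Define

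$$f_S(t)=\mathbb E\Big[1_{t<\zeta}\sum_{u,v\in S}y_{uv}I_{uv}(t)\Big].$$

Since ρ² = Σ I_{uv}, optional stopping gives

$$\int_0^Tf_S=\mathbb E[\rho(\zeta\wedge T)^2]-\rho(0)^2\le D\rho(0).\tag{3}$$

For the inequality, either ρ(0) ≥ D and the left side is zero, or ρ(ζ∧T) ≤ D always.

For a threshold δ, put

$$g_S(t)=\mathbb E\Big[1_{t<\zeta}\sum_{u,v\in S:\ y_{uv}>\delta}I_{uv}(t)\Big].$$

Then δg_S ≤ f_S. Optional stopping also gives g_S(t) ≤ g_S(t′) + ∫_{t′}^t f_S for t′ ≤ t. If t ≥ 1/δ, averaging over t′ ∈ [t − 1/δ, t] yields

$$g_S(t)\le2\int_{t-1/\delta}^tf_S.\tag{4}$$

Take s_i = (1 + 1/η)^i for 0 ≤ i ≤ m, so that s_m ≤ T. For s = s_i with i < m and t = T − s_i, the interval in (4) is [T − s_{i+1}, T − s_i]. These m intervals lie in [0,T] and have disjoint interiors.

The initial values satisfy Σ_S w_S x_S ρ_S(0) ≤ μC. By (3) and (4), some choice s = s_i has

$$\sum_Sw_Sx_S\,g_S(T-s)\le2D\mu C/m.$$

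By Markov's inequality, Pr[S is bad] ≤ ρ_S(0)/D + 2L·g_S(T−s). Summing and using (2) gives at most μC/D + 4LDμC/m ≤ 2C/h. ∎

Fix this s for the rest of the proof.

### 3.3 A stable container

In this subsection A is fixed and everything is deterministic. We show that each W ⊆ A has a cheap fractional cover, apart from a small fractional remainder that depends only weakly on W.

For a good set S, call v ∈ S ∩ A *crowded in S* if it is close to more than a/(2L) elements of S ∩ A. At most a elements are crowded in S.

Let S° consist of the v ∈ S ∩ A that are not crowded in S and for which S is affordable. For bad S, put S° = ∅. Let β_v be the x-mass of the bad sets that are affordable for v.

For W ⊆ A, let N_S(W) be the largest size of a subset of S° ∩ W with no two distinct elements close. Define N_{S,v}(W) in the same way, allowing only elements that are not close to v.

**Lemma 9.** To each W ⊆ A we can assign numbers λ_v(W) ∈ [0,1] for v ∈ A, and numbers z_S(W) ≥ 0, such that:

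(i) Σ_{S: v∈S°} z_S ≥ 1 − λ_v for every v ∈ W.

(ii) Σ_S w_S z_S ≤ 4π(A)/(aD) + 4D^{L−1} Σ_S w_S x_S·1[N_S(W) ≥ L].

(iii) Σ_{v∈A} c_v(λ_v − 4β_v)⁺ ≤ 12aC.

(iv) |λ_v(W) − λ_v(W′)| ≤ Kδ|W∖W′| for all v ∈ A and W′ ⊆ W.

*Proof.* Put θ_j = 4D^j and λ_v^L = 1; superscripts on λ, φ and d are indices. For j = L−1, …, 0, define for all sets S and all v ∈ A

$$\varphi_S^j=\min\Big\{1,\big(\lambda^{j+1}(S^\circ)/a-1\big)^+\Big\},$$

$$d_v^j=\theta_j\sum_{S:\,v\in S^\circ}x_S\,\varphi_S^j\,1[N_{S,v}\ge j],\qquad \lambda_v^j=(\lambda_v^{j+1}-d_v^j)^+.$$

Finally, set

$$\lambda_v=\lambda_v^0,\qquad z_S=x_S\sum_{j=0}^{L-1}\theta_j\,\varphi_S^j\,1[N_S\ge j+1].$$

**(i)** If v ∈ W ∩ S° and N_{S,v} ≥ j, then adding v shows N_S ≥ j+1. So the left side is at least Σ_j d_v^j ≥ 1 − λ_v.

**(ii)** The term j = L−1 is bounded by the second summand.

Let j ≤ L−2, and suppose that φ_S^j > 0 and N_S ≥ j+1. Then λ^{j+1}(S°) > a. Choose j+1 elements witnessing N_S ≥ j+1. None is crowded, so at most a/2 elements of S° are close to any of them. Therefore

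$$\sum_{v\in S^\circ}1[\lambda_v^{j+1}>0]\;1[N_{S,v}\ge j+1]\ge a/2.$$

We also have φ_S^j ≤ φ_S^{j+1}, θ_j = θ_{j+1}/D, and w_S ≤ 2π_v for v ∈ S°. Combining these facts,

$$\sum_Sw_Sx_S\theta_j\varphi_S^j\,1[N_S\ge j+1]\le\frac4{aD}\sum_{v\in A}\pi_v\,1[\lambda_v^{j+1}>0]\,d_v^{j+1}.$$

If λ_v^{j+1} > 0, then d_v^{j+1} = λ_v^{j+2} − λ_v^{j+1}. Summing over j therefore telescopes to at most 4π(A)/(aD).

**(iii)** Let γ_v be the x-mass of the good sets in which v is crowded. Suppose λ_v > 0. Then d_v^0 < 1, that is, Σ_{S: v∈S°} x_S φ_S^0 < 1/4. The affordable sets for v have mass at least 1/2, so

$$\tfrac14\le\beta_v+\gamma_v+\sum_{S:\,v\in S^\circ}x_S(1-\varphi_S^0).$$

Multiply by 4λ_v and use λ_v ≤ 1. For every v ∈ A we obtain

$$(\lambda_v-4\beta_v)^+\le4\gamma_v+4\lambda_v\sum_{S:\,v\in S^\circ}x_S(1-\varphi_S^0).$$

Multiply by c_v and sum over v, using c_v ≤ w_S for v ∈ S. The first terms contribute at most 4aC. If φ_S^0 < 1, then λ(S°) ≤ λ¹(S°) < 2a, so the second terms contribute at most 8aC.

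**(iv)** Let r = |W∖W′| and Δ_j = max_v |λ_v^j(W) − λ_v^j(W′)|. Since |S°| ≤ Da, the value φ_S^j changes by at most DΔ_{j+1}.

Fix v. The value N_{S,v} changes only if S contains an element of W∖W′ that is not close to v. The sets S ∋ v with this property have total mass at most rδ. Hence

$$\Delta_j\le\Delta_{j+1}+\theta_j(D\Delta_{j+1}+r\delta).$$

It follows that Δ_j + rδ ≤ 5D^L(Δ_{j+1} + rδ). Since Δ_L = 0, we get Δ₀ ≤ Krδ. ∎

### 3.4 The cost of the greedy phase

When the greedy algorithm buys a set, divide its cost equally among the newly covered elements. This defines prices p_v for v ∈ U, and the phase costs p(U).

We use Chvátal's observation [C]: if X ⊆ S ∩ U, then the i-th last element of X to be covered has price at most w_S/i. This holds because S was available at that moment. In particular,

$$p_v\le c_v,\qquad p(X)\le w_SH_{|X|}.\tag{5}$$

Write ℓ_v(W) = (λ_v(W) − 4β_v)⁺ ∈ [0,1]. This function also satisfies Lemma 9(iv).

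**Lemma 10.** E Σ_{v∈U} p_v ℓ_v(U) ≤ 13C.

*Proof.* Condition on A and fix v ∈ A. Obtain U^v from A by removing the sets that ring in (T−s, T] and do not contain v. The event v ∈ U has probability 1/a and is independent of U^v. On this event, U = U^v.

Now take fresh independent clocks for the sets containing v and run them for time s. Remove from U^v the sets that ring, and call the result Ũ. Then Ũ has the same conditional law as U. By Lemma 9(iv),

$$\ell_v(U^v)\le\ell_v(\tilde U)+\sum_{R\ni v\text{ whose fresh clock rings}}\min\{1,K\delta|R\cap U^v|\}.$$

The fresh clock of R rings with probability at most sx_R. Put X_R = |R ∩ U|. Averaging over the fresh clocks, we get on the event v ∈ U

$$p_v\ell_v(U)\le c_v\,\mathbb E[\ell_v(\tilde U)\mid A,U^v]+s\,p_v\sum_{R\ni v}x_R\min\{1,K\delta X_R\}.$$

Sum this over v ∈ U. By independence and Lemma 9(iii), the first terms have conditional expectation

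$$\frac1a\sum_{v\in A}c_v\,\mathbb E[\ell_v(U)\mid A]\le12C.$$

By (5), the second terms total at most s Σ_R w_R x_R min{1, KδX_R} H_{X_R}. For every integer X ≥ 0,

$$\min\{1,K\delta X\}\,H_X\le K\delta X\,(1+\ln(1/\delta)).$$

For X ≤ 1/δ this is immediate. For X > 1/δ it holds because (1 + ln X)/X is decreasing.

Finally, sδ = η and 1/δ ≤ T, and unconditionally Σ_R w_R x_R E X_R ≤ μC. So the second terms have expectation at most ηK(1 + ln T)μC = C. ∎

We can now finish. Call v ∈ U *expensive* if p_v ≥ π_v/μ. The other elements have total price at most π(U)/μ.

Suppose S is affordable for exactly r ≥ 1 expensive elements. Each has price at least w_S/(2μ), while the first one covered has price at most w_S/r. Thus r ≤ 2μ, and by (5) their total price is at most h·w_S.

Apply Lemma 9 with W = U. By (i), each v ∈ U satisfies

$$1\le\sum_{S:\,v\in S^\circ}z_S+4\beta_v+\ell_v(U).$$

The first two terms involve only sets affordable for v. Multiplying by p_v and summing over the expensive elements gives

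$$p(U)\le\frac{\pi(U)}\mu+h\sum_Sw_Sz_S+4h\sum_{S\text{ bad}}w_Sx_S+\sum_{v\in U}p_v\ell_v(U).\tag{6}$$

The first term has expectation e^{−T}π(V)/μ ≤ C. The third has expectation at most 8C by Lemma 8. The fourth has expectation at most 13C by Lemma 10.

For the second term, let G ⊆ A consist of L elements, no two of them close. By inclusion–exclusion, the sets meeting G have mass at least L − δL²/2. Hence Pr[G ⊆ U | A] ≤ a^{−L}e^{ηL²/2} ≤ 2a^{−L}. Since |S°| ≤ Da and L ≥ 3D²,

$$\Pr[N_S(U)\ge L\mid A]\le\frac{2D^L}{L!}\le2\Big(\frac{eD}L\Big)^L\le2D^{-L}.$$

Also E π(A) ≤ aμC. Lemma 9(ii) therefore gives

$$h\,\mathbb E\sum_Sw_Sz_S\le h\Big(\frac{4\mu}D+\frac8D\Big)C\le5C.$$

Adding the four bounds in (6) gives E p(U) ≤ 27C. The total expected cost is at most (T + 27)C, which proves Theorem 2. ∎
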